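\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vac}{|0\rangle}

\begin{document}

\title{Exact tensor networks for chiral topological phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a single tensor of finite bond dimension whose contractions on a
sequence of tori lie in the gapped phase of the $p+ip$ superconductor. The
same is done for the Chern insulator and, with ordinary spins, for all phases
of Kitaev's sixteenfold way, including the non-abelian Ising phase. The states
are translation invariant. Their correlations, and the couplings of their
gapped parent Hamiltonians, decay as a stretched exponential. Thus exact
tensor networks are not confined to the phases of Turaev--Viro type, and
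chirality does not force them to have power law correlations.
\end{abstract}

\maketitle

\section{Introduction}

Kitaev's lattice models \cite{Kit1} turn algebraic data into exactly solvable
topological phases. The data can be a finite group, a $C^*$-Hopf algebra
\cite{BMCA} or, by the work of Chang \cite{Cha}, a $C^*$-quantum groupoid
attached to a suitable unitary fusion category. Chang identified the ground
spaces of the last models with those of the Levin--Wen models \cite{LW}, and
hence with the state spaces of Turaev--Viro theories. The ground states of
Kitaev and Levin--Wen models are projected entangled pair states (PEPS): they
are obtained exactly by repeating one finite tensor over the lattice
\cite{BAV,GLSW,BMCA}.

The anyons of all these models form Drinfeld centers. It is a long-standing
question whether exact tensor networks can also reach gapped \emph{chiral}
phases; see the review \cite{CPSV}. The evidence has been negative. Dubail and
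Read \cite{DR} proved that a translation invariant Gaussian PEPS with nonzero
Chern number has no gapped short range parent Hamiltonian. The known chiral
PEPS, both free \cite{DR,WTSC} and interacting \cite{YWTSC,PCS}, show long
range tails in their correlations. The positive results that we know of give
up exactness or finiteness. Unique gapped ground states on a square can be
approximated with a bond dimension polynomial in the system size \cite{OAI}.
Chiral invertible phases have representatives with finite range correlations
if the sites are infinite dimensional \cite{JST}.

In this paper we show that chiral phases do contain exact PEPS. For each
$\nu\geq1$ we construct one fermionic tensor, independent of the position and
of the system size. On all large tori of side $L=16^\mu$, its contraction is
obtained from $\nu$ copies of the $p+ip$ state by a quasi-local unitary
evolution, with bounds independent of $L$ (Theorem~\ref{thm:fermion}). For
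$\nu=2$ the evolution conserves charge, and the state is a Chern insulator.
Gauging the fermion parity gives an ordinary spin PEPS in Kitaev's phase with
chiral central charge $\nu/2$ (Theorem~\ref{thm:spin}). All tails are bounded
by $Ce^{-r^a}$ for some $a>0$. We do not obtain $a=1$.

The construction starts from two known facts. A Chern insulator can be built
scale by scale with quasi-local unitaries \cite{SM,Chu}. A two dimensional
network that is built scale by scale can be flattened to a PEPS of bounded
bond dimension \cite{BKE}. We observe that the flattening leaves enough room
to carry out the step at scale $\ell$ with error $\exp(-\ell^c)$, and that
errors of this size do not change the phase. The main difficulty is
translation invariance. A fixed hierarchy of sublattices leaves a trace in the
state, and summing over its translates would create long range order. We
therefore use random sublattices, determined by the contents of local
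registers, and take the uniform superposition of all contents. The result is
not Gaussian, which is why \cite{DR} does not apply. Along the way we use
quadrature weights as in irregular sampling \cite{FG}, a local factorization
of time evolutions in the manner of \cite{Osb,HHKL}, and the classical
encoding of computations in tilings \cite{Rob}.

The paper is organized as follows. Section 2 recalls tensor networks and
phases, and section 3 recalls the $p+ip$ state and shows how to sample it. In
section 4 and section 5 we construct random nets and an exact renormalization
scheme based on them. In section 6 we replace this scheme by circuits and
prove that the phase is unchanged. In section 7 the circuits are encoded in
one tensor. Section 8 treats spin systems.

\section{Tensor networks and phases}

Let $\Lambda=(\Z/L\Z)^2$ with the sup distance, and let $D(x,r)$ be the closed
ball about $x$. Each site carries finitely many fermion modes and a finite
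dimensional bosonic register. Fermions are antiperiodic: we label them by
$x\in\Z^2$ and set $c_{x+Le_i}=-c_x$. The translation $T_z$ sends $c_x$ to
$c_{x+z}$, fixes the vacuum $\vac$ and shifts the registers.

\subsection{Tensor networks}
The wires of a network carry finite dimensional $\Z_2$-graded spaces, and its
tensors are even. With the Koszul sign rule, the contraction does not depend
on the order of contraction or on the way the wires are drawn
\cite{KSVC,BWHV}. A circuit of even gates is such a network. For a network
drawn on $\Lambda$, we insert the parity operator whenever a wire crosses a
side of the square $[0,L)^2$. This is the antiperiodic boundary condition.
Parity operators pass through even tensors, so translating a network by $z$
changes its contraction by $T_z$.

\begin{definition}
Let $\mathcal H$ be the Hilbert space of a site and let
$A:V\otimes V\to\mathcal H\otimes V\otimes V$ be an even map from the left and
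bottom legs to the physical, top and right legs. The \emph{uniform PEPS}
$\Psi_L(A)$ is the contraction of one copy of $A$ at each site of $\Lambda$.
Its bond dimension is $\dim V$.
\end{definition}

If $\mathcal H$ and $V$ are purely even, this is an ordinary PEPS with
periodic boundary conditions. We can add to $A$ classical labels from a finite
alphabet, subject to translation invariant rules of finite range, and let the
rest of the tensor depend on them. This costs a finite factor in $\dim V$. The
contraction is then a sum over the admissible labelings.

\subsection{Phases}
Let $\ell\geq2$ and $0<a<1$. An even operator $O$ is
\emph{$(\ell,a)$-local at $x$} if $\|O\|\leq\ell$ and, for each $r\geq0$,
there is an even $O_r$ supported in $D(x,r)$ with
$\|O-O_r\|\leq\ell e^{-(r/\ell)^a}$. An \emph{$(\ell,a)$-evolution} is a
unitary generated in time at most $\ell$ by a sum $\sum_xh_x(t)$, where
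$h_x(t)$ is anti-Hermitian, piecewise continuous in $t$, and $(\ell,a)$-local
at $x$.

\begin{definition}\label{def:phase}
Two families of unit vectors $\Psi_L$ and $\Omega_L$ are \emph{in the same
phase} if, up to a scalar, $\Psi_L=U_L\Omega_L$ for $(\ell,a)$-evolutions $U_L$
with $\ell$ and $a$ independent of $L$.
\end{definition}

The usual definition only asks for tails that decay faster than every power,
so this one is more restrictive.

\begin{lemma}\label{lem:LR}
If $O$ is $(\ell,a)$-local at $x$ and $U$ is an $(\ell,a)$-evolution, then
$UOU^\dag$ and $U^\dag OU$ are $(\ell^C,a)$-local at $x$, where $C$ depends
only on $a$.
\end{lemma}

\begin{proof}
Write each $h_x$ as a telescoping sum of terms supported in balls about $x$.
Let $F(r)=(1+r)^{-3}e^{-(r/C\ell)^a}$ with $C$ large. The resulting
interaction has $F$-norm bounded by a power of $\ell$. For even $O_1,O_2$ with
disjoint supports $E_1,E_2$, the Lieb--Robinson bound \cite{NSY} gives
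$$\|[UO_1U^\dag,O_2]\|\leq\|O_1\|\,\|O_2\|\,e^{\ell^{C}}
\sum_{y\in E_1,\,z\in E_2}F(|y-z|),$$
after increasing the exponent $C$. The same holds for the interaction
restricted to a ball. Evolve $O_{r/2}$ by the interaction restricted to
$D(x,r)$. By Duhamel's formula the result is within
$\exp(\ell^{C'}-(r/C'\ell)^a)$ of $UOU^\dag$. We use this approximation when
$r$ exceeds a large power of $\ell$, and the approximation $0$ otherwise.
Finally, $U^\dag$ is also an $(\ell,a)$-evolution.
\end{proof}

Suppose that $\Omega_L$ is the unique ground state of a uniformly gapped
Hamiltonian with terms that are local in this sense. By Lemma~\ref{lem:LR}, so
is every family in the same phase. The clustering argument of \cite{HK} then
gives stretched exponential decay of its correlations.

\section{The $p+ip$ superconductor}

Let $\eta(t)=(1+e^{1/(1-t)-1/t})^{-1}$ for $0<t<1$, with $\eta=1$ for $t\leq0$
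and $\eta=0$ for $t\geq1$. For $q\in\mathbb R^2$, with Euclidean length $|q|$,
put $\chi_k(q)=\eta(|q|-k)$. For $k\geq1$ these are compactly supported
functions of Gevrey class $2$. The Fourier transform of such a function $g$,
and its gradient, are $O(e^{-c|x|^{1/2}})$. Let $8\leq\xi\leq L$. By Poisson
summation, the periodic or antiperiodic convolution kernel $g_\xi$ with symbol
$g(\xi q)$ satisfies
\begin{equation}\label{eqn:kernel}
|g_\xi(x)|+\xi\,|g_\xi(x+e_i)-g_\xi(x)|\leq C\xi^{-2}e^{-3(|x|/\xi)^{1/3}}.
\end{equation}

Consider one mode per site, with momenta
$q\in\frac{2\pi}{L}(\Z+\frac12)^2$. Put $\theta=\frac\pi2\chi_1$ and
$e^{i\varphi(q)}=(q_1+iq_2)/|q|$, and define
$$Q_\xi=\frac12\sum_q\theta(\xi q)e^{i\varphi(q)}c_q^\dag c_{-q}^\dag-h.c.,
\qquad\Phi(\xi)=e^{Q_\xi}\vac .$$
On each pair $\pm q$ this state is
$(\cos\theta+e^{i\varphi}\sin\theta\,c_q^\dag c_{-q}^\dag)\vac$. Its Bloch
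vector has polar angles $(2\theta,\varphi)$, and it defines a smooth map of
degree $\pm1$ from the Brillouin zone to the sphere. So for fixed $\xi$ the
state $\Phi(\xi)$ is the $p+ip$ superconductor in its weak pairing phase
\cite{RG}. It is the unique ground state of a quadratic Hamiltonian with flat
bands, whose couplings obey \eqref{eqn:kernel} away from the diagonal. The
operators $Q_\xi$ commute with each other.

From now on a site has two modes $c_{x,\alpha}$, where the \emph{layer}
$\alpha$ is an integer mod $2$. Call a function $w:\Lambda\to[0,\infty)$
\emph{$\xi$-exact} if the Fourier coefficients of $w-1$ vanish for
$|q|\leq6/\xi$. Write $Q[w,\alpha]$ for the result of substituting
$\sqrt{w(x)}\,c_{x,\alpha}$ for $c_x$ in a pairing operator $Q$, and put
$$\Phi(\xi;w,\alpha)=e^{Q_\xi[w,\alpha]}\vac .$$

\begin{lemma}\label{lem:sample}
Let $\xi\leq\xi'$. Suppose that $w$ is $\xi$-exact and $w'$ is $\xi'$-exact.
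Let $g$ be the antiperiodic kernel with symbol $\chi_2(\xi'q)$, and put
\begin{align*}
X&=\frac\pi2\sum_{x,y}\sqrt{w(x)}\,g(x-y)\sqrt{w'(y)}\;
c_{x,\alpha}^\dag c_{y,\alpha+1}-h.c.,\\
Y&=(Q_\xi-Q_{\xi'})[w,\alpha].
\end{align*}
Then $e^Ye^X\,\Phi(\xi';w',\alpha+1)=\Phi(\xi;w,\alpha)$.
\end{lemma}

\begin{proof}
Let $f$ be a one particle wave function with frequencies $|q|\leq2/\xi'$. Then
$(w-1)f$ and $(w'-1)f$ have no frequencies with $|q|\leq4/\xi'$. Hence
$g*(wf)=g*(w'f)=f$. Let $Ff$ denote $\sqrt wf$ in layer $\alpha$, and let
$F'f$ denote $\sqrt{w'}f$ in layer $\alpha+1$. The one particle operator of $X$
sends $F'f$ to $\frac\pi2Ff$ and $Ff$ to $-\frac\pi2F'f$. Its exponential
therefore sends $F'f$ to $Ff$. Since $X\vac=0$, we get
$e^X\Phi(\xi';w',\alpha+1)=\Phi(\xi';w,\alpha)$.

If $f_1,f_2$ have frequencies $|q|\leq2/\xi$, then
$\sum w\bar f_1f_2=\sum\bar f_1f_2$. So the substitution preserves the
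anticommutation relations of all modes that occur in $Q_\xi$ and $Q_{\xi'}$.
Hence $Q_\xi[w,\alpha]$ and $Q_{\xi'}[w,\alpha]$ commute, and the lemma
follows.
\end{proof}

This is an equality of vectors, with no phase factor depending on $w$ or $w'$.
That matters because we shall superpose different weights.

\section{Random nets}

Fix a small rational $\epsilon\in(0,\frac1{10}]$, to be chosen in section 7,
and then a large integer $j_0$. For $j\geq0$ put
$$m_j=16^{\lceil(1+\epsilon)^{j+j_0}\rceil},\qquad
\lambda_j=(m_0m_1\cdots m_j)^3,\qquad
\ell_0=1,\quad\ell_{j+1}=\lambda_j\ell_j,$$
$$R_j=\ell_{j+1}/m_j,\qquad\xi_j=\ell_{j+1},\qquad\rho_j=\ell_{j+3},\qquad
b_j=\ell_{j+4}.$$
All of these are powers of $16$. As $j\to\infty$,
\begin{equation}\label{eqn:scales}
\frac{\log\lambda_j}{\log\ell_j}\to\epsilon,\qquad
\frac{\log m_j}{\log\ell_j}\to\frac{\epsilon^2}{3(1+\epsilon)}.
\end{equation}
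Let $L=16^\mu>b_0$, and let the \emph{top level} $J$ be the least index with
$b_J\geq L$.

A quantity at level $j$ is \emph{moderate} if it is at most $\ell_{j+1}^C$. It
is \emph{negligible} if it is at most $C\exp(-\ell_{j+1}^c)$. Here $C,c>0$ do
not depend on $j$, on $L$ or on the contents of the registers. By
\eqref{eqn:scales}, $2^{-m_j}$ is negligible. An operator is \emph{moderately
local} if it is $(\ell,\frac13)$-local with $\ell$ moderate. An algorithm or a
circuit is \emph{cheap} if its running time or size is $O(\lambda_j^K)$, where
the exponent $K$ does not depend on $\epsilon$ or $j_0$. Note that $m_j$,
$\log\ell_j$ and $b_j/\ell_j$ are all $O(\lambda_j^5)$.

The register at $x$ holds a string $s(x)$ of $m_0^2$ bits. Probabilities refer
to the uniform distribution of $s$. We define nets
$\Lambda=S_0\supset S_1\supset\dots\supset S_J$, in which each point of $S_j$
carries a string of $m_j^2$ bits. At level $0$ this string is $s(x)$.

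Call $x\in S_j$ \emph{lit} if the first $\log_2(32\lambda_j^2)$ bits of its
string are zero. Let $d_j=2(m_{j+1}/m_j)^2$, which is at most $m_j/100$. We
put $x$ into $S_{j+1}$ if it is the only lit point in $D(x,\ell_{j+1})$, and
$D(x,\ell_{j+1}/2)$ contains at least $d_j$ points of $S_j$. Its new string is
the concatenation of the second halves of the strings of the first $d_j$ of
these points. Here and below, points in a ball are ordered lexicographically
by their positions relative to its center.

Distinct points of $S_j$ have distance at least $\ell_j$. The balls
$D(x,\ell_{j+1}/2)$ with $x\in S_{j+1}$ are disjoint, and the second halves
play no role in selecting $S_{j+1}$. So by induction, given $S_j$, the strings
of level $j$ are independent and uniform. Whether $x\in S_j$, and its string,
depend only on $s$ in $D(x,3\ell_j/2)$.

\begin{lemma}\label{lem:cover}
Call a site $y$ \emph{$j$-covered} if $D(y,R_j)$ meets $S_j$. This fails with
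probability at most $2^{-m_j}$.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial. Assume the claim for $j$, and fix a site $z$. With
probability at least $1-d_j2^{-m_j}\geq\frac12$, the sites $z+3iR_je_1$ with
$0\leq i<d_j$ are all $j$-covered. In that case $D(z,\ell_{j+1}/4)$ contains
at least $d_j$ points of $S_j$. Let $x$ be the first of them. There are at
most $9\lambda_j^2$ points of $S_j$ in $D(x,\ell_{j+1})$. So, given $S_j$, we
have $x\in S_{j+1}$ with probability at least
$(1-\frac9{32})/(32\lambda_j^2)$. Thus $D(z,\ell_{j+1}/4)$ meets $S_{j+1}$
with probability at least $1/(128\lambda_j^2)$.

These events are independent for $z$ in a grid of spacing $4\ell_{j+1}$. The
ball $D(y,R_{j+1})$ contains at least
$(R_{j+1}/4\ell_{j+1})^2=m_{j+1}^4\lambda_j^2/16$ of the balls
$D(z,\ell_{j+1}/4)$. Hence it misses $S_{j+1}$ with probability at most
$\exp(-m_{j+1}^4/2048)\leq2^{-m_{j+1}}$.
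\end{proof}

We also need a translation covariant way to order nearby gates. Let $j<J$ and
$P_j=64(\rho_j/\ell_j)^2$. Since $j_0$ is large, the unused bits in the first
half of the string of $x\in S_j$ suffice to give numbers
$a_1(x),\dots,a_{m_j}(x)$, independent and uniform in $\{1,\dots,P_j\}$. The
\emph{color} of $x$ is $(i,a_i(x))$, where $i$ is the first index such that
$a_i(x)\neq a_i(y)$ for all other $y\in S_j\cap D(x,2\rho_j)$. There are fewer
than $P_j/2$ such points $y$. So the probability that $x$ gets no color is at
most $2^{-m_j}$. Distinct points of the same color have distance greater than
$2\rho_j$. We number the colors $1,\dots,m_jP_j$, and give the number $0$ to
all remaining sites of $\Lambda$.

For $j<J$, call a site $x$ \emph{regular at level $j$} if all sites in
$D(x,2\rho_j)$ are $j$-covered and $(j+1)$-covered, and all points of $S_j$ in
this ball have a color. This depends only on $s$ in $D(x,5\rho_j)$. Call the
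top level \emph{regular} if all sites are $J$-covered and exactly one point of
$S_J$ has the largest string. In both cases, irregularity has negligible
probability. Every definition in this section commutes with translations of
$s$.

\section{Renormalization based on random nets}

Let $\pi_j(y)$ be the first point of $S_j\cap D(y,R_j)$, and let $\pi_j(y)=y$
if there is none. Put $\kappa_j(x)=|\pi_j^{-1}(x)|$. Then $\kappa_0=1$, and
$\kappa_j(x)=0$ if $x$ is $j$-covered and $x\notin S_j$. Let $\Gamma$ and
$\Gamma'$ be the periodic convolution operators with symbols $\chi_6(\xi_jq)$
and $\chi_7(\xi_jq)$. Define
$$M_j=\Gamma\,(\kappa_j-1)\,\Gamma',\qquad v_j=(1+M_j)^{-1}1,\qquad
w_j=\kappa_jv_j .$$

\begin{lemma}\label{lem:weights}
For every $s$ we have $\frac12\leq v_j\leq\frac32$, and $w_j$ is
$\xi_j$-exact. Changing $s$ outside $D(x,r)$ changes $v_j(x)$ by at most
$Ce^{-c(r/\xi_j)^{1/3}}$.
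\end{lemma}

\begin{proof}
The kernel of $M_j$ is real and equals
$$\sum_y\big[\Gamma(z-\pi_jy)\Gamma'(\pi_jy-z')-\Gamma(z-y)\Gamma'(y-z')\big].$$
Since $|\pi_jy-y|\leq\xi_j/m_j$, the bound \eqref{eqn:kernel} gives
$$\sup_z\sum_{z'}|M_j(z,z')|\,e^{(|z-z'|/\xi_j)^{1/3}}\leq C/m_j\leq\tfrac13 .$$
This norm is submultiplicative. The Neumann series gives the bounds on $v_j$.
Together with the resolvent identity it also gives the last assertion, because
$\kappa_j(y)$ depends only on $s$ in $D(y,\xi_j)$.

The function $v_j=1-M_jv_j$ has frequencies $|q|\leq7/\xi_j$, so
$\Gamma'v_j=v_j$. Therefore
\begin{equation}\label{eqn:fixed}
v_j=1+\Gamma v_j-\Gamma(\kappa_jv_j).
\end{equation}
The symbol of $\Gamma$ is $1$ for $|q|\leq6/\xi_j$. At these frequencies
\eqref{eqn:fixed} says that $w_j$ and $1$ have the same Fourier coefficients.
\end{proof}

For $j<J$, let $X_j$ and $Y_j$ be the operators of Lemma~\ref{lem:sample} for
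$(\xi,w)=(\xi_j,w_j)$, $(\xi',w')=(\xi_{j+1},w_{j+1})$ and $\alpha=j$. Put
$$U_j(s)=e^{Y_j}e^{X_j}\quad(j<J),\qquad
U_J(s)=e^{Y_J},\quad Y_J=Q_{\xi_J}[w_J,J].$$
Since $w_0=1$, Lemma~\ref{lem:sample} gives, for \emph{every} $s$,
\begin{equation}\label{eqn:ideal}
U_0(s)U_1(s)\cdots U_J(s)\vac=\Phi(\xi_0;1,0).
\end{equation}
The right side is the $p+ip$ state in layer $0$, with layer $1$ empty.

To treat $\nu$ copies, we give every mode $\nu$ flavors and sum every
quadratic operator over the flavors. The registers are shared. Nothing else
changes, and we omit the flavors from the notation. Let $|+\rangle$ be the
uniform superposition of all $s$. This is a product state. Our reference state
is
$$\Omega_L=|+\rangle\otimes\Phi(\xi_0;1,0)^{\otimes\nu}.$$

We next factor $U_j$ for $j<J$. Let $Z$ be $X_j$ or $Y_j$. Let $Z_{\leq k}$ and
$Z_{<k}$ consist of the terms of $Z$ whose two sites both have color numbers
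$\leq k$, respectively $<k$. Then
\begin{equation}\label{eqn:blocks}
e^Z=I_{m_jP_j}(1)\cdots I_1(1)I_0(1),\qquad
I_k(t)=e^{tZ_{\leq k}}e^{-tZ_{<k}}.
\end{equation}
Write $Z_{\leq k}-Z_{<k}=\sum_x\Delta_x$, where $x$ runs over the sites with
number $k$ and $\Delta_x$ collects the terms that contain $x$. A term joining
two such sites is shared equally. Then
\begin{equation}\label{eqn:generator}
\dot I_k=I_k\sum_xh_x(t),\qquad h_x(t)=e^{tZ_{<k}}\Delta_xe^{-tZ_{<k}}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $0\leq t\leq1$. Regard $h_x(t)$ as an operator controlled by the
registers, equal to zero unless $x$ has number $k$. Then $h_x(t)$ is
moderately local at $x$. Deleting from $Z$ the terms not supported in
$D(x,\rho_j)$ changes $h_x(t)$ by a negligible amount.
\end{lemma}

\begin{proof}
The symbol of $Q_{\xi_j}-Q_{\xi_{j+1}}$ is a sum of $\log_2\lambda_{j+1}$
dilates of the Gevrey function $(\theta(q)-\theta(2q))e^{i\varphi(q)}$. So the
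kernel in $Z$ is a sum of at most that many kernels obeying
\eqref{eqn:kernel}, with $\xi_j\leq\xi\leq\xi_{j+1}$. For $X_j$ there is one
kernel, with $\xi=\xi_{j+1}$. The first assertion now follows from Lemmas
\ref{lem:weights} and \ref{lem:LR}.

For the second, fix $s$. Put $f=\sqrt{w_j}$ on layer $j$ and
$f=\sqrt{w_{j+1}}$ on layer $j+1$. Modes with $f=0$ do not occur in $Z$. On the
other modes $2^{-1/2}\leq f\leq\xi_{j+1}$. A ball of radius $r\geq\xi_i$ has
$w_i$-mass $O(r^2)$. Hence the one particle matrix of $Z$, acting on creation
and annihilation operators, satisfies
$$\sum_z|Z(y,z)|\,f(z)\,e^{(|y-z|/\xi_{j+1})^{1/3}}
\leq C\log\lambda_{j+1}\cdot f(y).$$
This remains true when terms are deleted. So the matrix entries of $e^{tZ'}$,
for any partial sum $Z'$ of $Z$ and $|t|\leq1$, are at most a moderate
multiple of $e^{-(|y-z|/\xi_{j+1})^{1/3}}$. In Duhamel's formula for the change
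of $h_x(t)$, every term connects $x$ to the complement of $D(x,\rho_j)$. The
change is thus at most a moderate multiple of $\exp(-c\lambda_{j+2}^{1/3})$.
\end{proof}

\section{Circuits based on random nets}

\subsection{The gates}
Three Majorana operators generate a group $Spin(3)\cong SU(2)$ of even
unitaries. Fix a finite subset of $SU(2)$ with algebraic entries that is closed
under inverses and generates a dense subgroup. An \emph{elementary gate} is one
of its elements acting on three Majorana operators, in the same way on each
flavor. The Solovay--Kitaev theorem \cite{DN} says that any element of $SU(2)$
can be approximated within $\delta$ by a word in this set, and that the word
can be found in time polynomial in $\log(1/\delta)$.

\begin{lemma}\label{lem:compile}
There is a cheap deterministic algorithm with the following property. Let
$j<J$, let $Z$ be $X_j$ or $Y_j$, and let $x\in S_j$ be regular with color $k$.
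The input consists of the points of $S_j\cap D(x,5\rho_j)$, in coordinates
relative to $x$, and their strings. The output consists of
\begin{enumerate}
\item an anti-Hermitian quadratic operator $Z^x$ of the same form as $Z$, on
the modes at $S_j\cap D(x,\rho_j)$, which differs negligibly from the part of
$Z$ supported in $D(x,\rho_j)$;
\item a word $G_x$ in elementary gates on these modes, with
$$\|G_x-e^{Z^x_{\leq k}}e^{-Z^x_{<k}}\|\leq2^{-m_j}.$$
\end{enumerate}
If the top level is regular, let $x$ be the point with the largest string. From
$S_J-x$ the algorithm computes $Y^x$, negligibly close to $Y_J$, and a word
$G_x$ on the modes at $S_J$ that is within $2^{-m_J}$ of $e^{Y^x}$.
\end{lemma}

\begin{proof}
Let $i\in\{j,j+1\}$. By regularity, $\kappa_i$ vanishes on
$D(x,2\rho_j)\setminus S_i$. For $y\in S_i$, the number $\kappa_i(y)$ counts
the sites of $D(y,R_i)$ that lie in no ball $D(y',R_i)$ about an earlier point
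$y'\in S_i$. It is found cheaply by cutting along the sides of these squares.

To find $v_i$, iterate \eqref{eqn:fixed} $m_j$ times, starting from $1$. This
sums the Neumann series up to an error $O(3^{-m_j})$. Each iterate $v$ has
frequencies $|q|\leq7/\xi_i$. So the sum over $\Lambda$ defining $\Gamma v$
equals $(\xi_i/16)^2$ times the sum over the grid of spacing $\xi_i/16$
through $x$. Thus we only need values on this grid and on $S_i$. Restrict all
sums to $D(x,2\rho_j)$. By \eqref{eqn:kernel}, this changes the values in
$D(x,\rho_j)$ by at most $C^{m_j}\exp(-\lambda_{j+2}^{1/3})$. That is
negligible, since $\lambda_{j+2}^{1/3}\geq m_j^3$. Only $O((b_j/\ell_j)^2)$
points remain. The kernels are Fourier transforms of explicit Gevrey
functions. By Poisson summation, Riemann sums compute $p$ binary digits of them
in time polynomial in $p$ and $\lambda_j$. This proves (1). The same
computation applies at the top level, where the kernel of $Q_{\xi_J}$ is a sum
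over $O((L/\xi_J)^2)$ momenta.

For (2), we must compile $e^B$, where $B$ is a real combination of products
$\gamma_a\gamma_b$, $a\neq b$, of $N$ Majorana operators. Here $N$ and the sum
of the absolute values of the coefficients are polynomial in $b_j/\ell_j$.
Write $e^B=(e^{B/n})^n$, with $n$ polynomial and so large that the rotation
induced by $e^{B/n}$ is within $N^{-10}$ of the identity. Gaussian elimination
factors this rotation into at most $N^2$ plane rotations by small angles. The
product of their lifts near $1$ equals $e^{B/n}$, since both are close to $1$
in $Spin(N)$. Now apply the Solovay--Kitaev theorem to each factor.
\end{proof}

We define $W_j(s)$ by changing $U_j(s)$ as follows. For $j<J$, replace
$I_0(1)$ in \eqref{eqn:blocks} by $1$. For $k\geq1$, replace $I_k(1)$ by the
product of the $G_x$ over all regular $x$ of color $k$. These gates are even
and have disjoint supports, so they commute. Let $W_J(s)=G_x$ if the top level
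is regular, and $W_J(s)=1$ otherwise. For every $s$, the unitary $W_j(s)$ acts
only on the modes at $S_j$. Write $W_j=\sum_s|s\rangle\langle s|\otimes W_j(s)$,
and similarly for $U_j$. Our state is
\begin{equation}\label{eqn:state}
\Psi_L=W_0W_1\cdots W_J\,(|+\rangle\otimes\vac).
\end{equation}

The algorithm uses only relative coordinates. Choosing another lift of $x$ to
$\Z^2$ multiplies all modes by the same sign, which does not change an even
gate. Hence each $W_j$ commutes with translations, and
\begin{equation}\label{eqn:invariant}
T_z\Psi_L=\Psi_L\qquad\text{for all }z.
\end{equation}

\subsection{The phase of $\Psi_L$}
The errors at regular sites are small. The errors at irregular sites are large
but rare. We show that a small generator reproduces the effect of both on the
state.

\begin{prop}\label{prop:phase}
The families $\Psi_L$ and $\Omega_L$ are in the same phase.
\end{prop}

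\begin{proof}
We build $U_0\cdots U_J$ and $W_0\cdots W_J$ from left to right, as solutions
of
$$\dot{\mathcal U}=\mathcal U\sum_xh_x(t),\qquad
\dot{\mathcal W}=\mathcal W\sum_xh'_x(t).$$
Each factor $I_k$ in \eqref{eqn:blocks} takes two units of time. In the first,
$h_x$ is given by \eqref{eqn:generator}. If $k\geq1$ and $x$ is regular of
color $k$, then $h'_x$ is given by the same formula for $Z^x$. In the second,
$h_x=0$, and for these $x$ we let $h'_x$ be the principal logarithm of
$e^{Z^x_{<k}}e^{-Z^x_{\leq k}}G_x$. In all other cases $h'_x=0$. The top level
is treated in the same way, with the generators $Y_J$ and $Y^x$ counted as
single terms at the origin.

Call the time interval belonging to $U_j$ and $W_j$ \emph{stage $j$}. Its
length is moderate. All its terms are diagonal in $s$ and moderately local. For
$h_x$ this is Lemma~\ref{lem:local}, while $h'_x$ is supported in a ball of
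moderate radius. At the top level $L$ itself is moderate.

Let $B_x$ be the projection onto those $s$ for which $x$, or the top level if
$j=J$, is irregular. Then $\|(h'_x-h_x)(1-B_x)\|$ is negligible. For $k\geq1$
this follows from Lemmas \ref{lem:local} and \ref{lem:compile}, and at the top
level from Lemma~\ref{lem:compile}. A regular site with number $0$ is not in
$S_j$. So it has $w_j(x)=w_{j+1}(x)=0$, and $h_x=0$.

Put $\mathcal V=\mathcal W\mathcal U^\dag$. By \eqref{eqn:ideal}, the path
$\mathcal V(t)\Omega_L$ runs from $\Omega_L$ to $\Psi_L$. We have
$$\dot{\mathcal V}=\mathcal V\sum_xE_x,\qquad
E_x=\mathcal U(h'_x-h_x)\mathcal U^\dag .$$
Let $\Pi_x$ project the registers in $D(x,5\rho_j)$, or all registers if
$j=J$, onto their uniform superposition. Then $\Pi_x\Omega_L=\Omega_L$. Also
$\|B_x\Pi_x\|^2$ is the probability of irregularity, which is negligible. Since
$\mathcal U$ commutes with $B_x$, the norm $\|E_x\Pi_x\|$ is negligible.
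Define
$$K_x=E_x\Pi_x+\Pi_xE_x-\Pi_xE_x\Pi_x .$$
This operator is anti-Hermitian, its norm is at most $3\|E_x\Pi_x\|$, and
$K_x\Omega_L=E_x\Omega_L$. Therefore
$$\frac d{dt}\,\mathcal V\Omega_L
=\Big(\sum_x\mathcal VK_x\mathcal V^\dag\Big)\mathcal V\Omega_L .$$

During stage $j$, the unitaries $\mathcal U$ and $\mathcal W$ involve only the
levels $0,\dots,j$. They are $(\ell,\frac13)$-evolutions with $\ell$ moderate.
So three applications of Lemma~\ref{lem:LR} show that
$\mathcal VK_x\mathcal V^\dag$ is moderately local at $x$. Now compress stage
$j$ to a time interval of length $2^{-j-1}$. This multiplies the generator by
a moderate factor. Each resulting term has negligible norm and is
$(\ell_{j+1}^C,\frac13)$-local. If $r\geq\ell_{j+1}^{2C}$, it is within
$r^{1/2}e^{-r^{1/6}}$ of an operator supported in $D(x,r)$. If
$r<\ell_{j+1}^{2C}$, its norm is at most $C'\exp(-r^{c/2C})$. Hence all terms
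are $(\ell,a)$-local with $\ell$ and $a$ independent of $j$ and $L$. The total
time is less than $1$.
\end{proof}

\section{Uniform tensors}

\subsection{Hierarchical networks}
For $0\leq n\leq\mu$, divide $[0,L)^2$ into \emph{$n$-squares} of side $16^n$.
The \emph{parent} of an $n$-square is the $(n+1)$-square that contains it.

\begin{definition}
A family of networks on the tori of side $16^\mu$ is \emph{hierarchical} if
the following hold.
\begin{enumerate}
\item The tensors come from a fixed finite set. Each is attached to a square,
and the physical legs belong to the $0$-squares.
\item Each wire stays in one square, or joins two $n$-squares that touch on
the torus, or joins a square to its parent.
\item All $n$-squares carry the same tensors and the same pattern of wires,
internally, to their neighbors and to their children. They have $O(16^{n/10})$
tensors each. A Turing machine lists this pattern, given $(n,\mu)$, in time
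$\mu^{O(1)}16^{n/10}$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:hierarchy}
If $\epsilon$ is small enough, $\Psi_L$ is a nonzero multiple of the
contraction of a hierarchical network.
\end{prop}

\begin{proof}
A square of side $\ell_j$ contains at most one point of $S_j$. Associate with
it a \emph{slot}. A slot consists of classical wires, which record whether
there is such a point and give its position in the square and its string, and
of fermionic wires for the modes at that point. The fermionic wires of an empty
slot carry $\vac$. The slots of level $j<J$ are handled in the squares of side
$b_j$, and those of level $J$ in the $\mu$-square. Such a square has at most
$(b_j/\ell_j)^2$ slots.

Classical information moves upward. At each site a copy tensor joins the
physical register to the slot of level $0$. A square of level $j<J$ exchanges
its records with its eight neighbors. From these it computes its slots of level
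$j+1$, which it sends upward. It also computes the colors and the regularity of
its points, and the words $G_x$. By Lemma~\ref{lem:compile} this is done by a
cheap Boolean circuit. The same is true at the top level. We write Boolean
gates as tensors with entries $0$ and $1$. For each $s$, exactly one assignment
of the classical wires has nonzero weight, and its weight is $1$.

Fermions move downward. A square of level $j$ starts its fermionic wires in
$\vac$. If $j<J$, it receives the slots of level $j+1$ and moves their contents
into the corresponding slots of level $j$ by controlled swaps. The vacated
wires are closed by $\langle0|$. This is correct because
$W_{j+1}(s),\dots,W_J(s)$ act only on the modes at $S_{j+1}$.

The square then applies $W_j(s)$. For each factor in \eqref{eqn:blocks}, it
runs through its slots and through the positions in the word $G_x$. At each
position it runs through all elementary gates on the slots within distance
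$2\rho_j$, and applies each one under the control of a classical bit. All
squares do this in parallel. Simultaneous gates have disjoint supports, since
$b_j\geq16\rho_j$. A fermionic wire passes to a neighboring square when a gate
there uses it. The parity operators on the boundary of $[0,L)^2$ give the signs
$c_{x+Le_i}=-c_x$. In the top square these signs are supplied by controlled
parity gates. The fermionic wires of level $0$ end in the physical legs.

Squares of intermediate sizes only relay wires. Thus a square with side between
$b_{j-1}$ and $b_j$ carries a network which has size $O(\lambda_j^K)$, and
which can be listed in that time once $J$ is known. Here $K$ does not depend on
$\epsilon$. Choose $\epsilon\leq1/(20K)$. Then \eqref{eqn:scales} gives
$\lambda_j^K=O(\ell_j^{1/10})$, and $\ell_j\leq b_{j-1}$. The contraction is
$\sum_s|s\rangle\otimes W_0(s)\cdots W_J(s)\vac$.
\end{proof}

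\subsection{Encoding a hierarchical network in one tensor}

\begin{prop}\label{prop:uniform}
Let $\psi_L$ be the contractions of a hierarchical family. There is one even
tensor $A$ of finite bond dimension such that, for all large $\mu$,
$$\Psi_L(A)=-2\sum_{z\in\Lambda}T_z\psi_L .$$
\end{prop}

\begin{proof}
\emph{Step 1. Drawing the network.} Choose $n_0\geq3$ such that an $n$-square
has at most $2^{n-3}$ tensors for all $n\geq n_0$. Number them $v=0,1,\dots$,
and place tensor $v$ at the position
$$(x_{n,v},\,y_{n,v})=\big(4^n(1+4v),\ 4^n(1+2^nv)\big)$$
relative to the corner of its square. In base $4$, the lowest nonzero digit of
each coordinate is a $1$ in place $n$. So each row or column is used by at most
one pair $(n,v)$.

Draw each wire along the row of one end and then along the column of the other
end, staying inside the squares involved and their neighbors. For a wire
between a child and its parent, use the row of the child. On a row, give the
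wire the \emph{track} labeled by the leg at which it starts and by the
horizontal index of its square mod $16$. Do the same for columns. There are
boundedly many tracks, and wires on the same track do not overlap. Unused
segments of a track are capped at both ends by a fixed even basis vector.
Tracks that are unused along a whole line are set equal to this vector. The
tensors with $n<n_0$ and their wires are drawn in a fixed way inside each
$n_0$-square, on further tracks. We now have a PEPS of bounded bond dimension,
with position dependent tensors from a finite set.

\emph{Step 2. Four sequences determine the drawing.} Let $x$ be a column of
level $n'$ and let $y$ be a row of level $n$. The lowest nonzero digit of $x+y$
is $2$ if $n'=n$, and it is $1$ otherwise. If $n'=n$, then
$$x+y\equiv4^n(2+4v'+2^nv)\pmod{16^n},$$
and this residue determines $n$, $v$ and $v'$. Likewise, the lowest nonzero
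digit of $x+4y$ is $2$ exactly when $n'=n+1$. In that case
$$x+4y\equiv4^{n+1}(2+4v'+2^nv)\pmod{4\cdot16^n},$$
which again determines $n$, $v$ and $v'$, since $4v'<2^n$. Apart from the fixed
part with $n<n_0$, wires begin, end or turn only at sites of these two kinds.

Define sequences $\alpha,\beta,\gamma,\delta$ on $\Z/L\Z$ as follows. The
letter $\alpha(x)$ records $x$ mod $16^{n_0}$, the tracks used in column $x$,
and the index mod $256$ of the squares to which this column belongs. The letter
$\beta(y)$ records the same for rows. The letters $\gamma(z)$ and $\delta(z)$
are blank unless $z$ has the first, respectively the second, of the two forms
above. In that case the letter is a table. For each pair of indices mod $256$,
it says which tensor stands at the site and which wires turn there. The
alphabets are finite. The tensor at $(x,y)$ is a fixed function of
\begin{equation}\label{eqn:letters}
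\alpha(x),\quad\beta(y),\quad\gamma(x+y),\quad\delta(x+4y).
\end{equation}

A multitape Turing machine prints the four sequences in time $O(L)$. Indeed,
the entries belonging to level $n$ have period $\min(16^{n+2},L)$. There are
$O(16^{n/5})$ of them in a period, and all levels together can be listed and
sorted in time $o(L)$. The machine takes $n=n_0,\dots,\mu$ in turn, repeats the
word obtained so far up to the new period, and inserts the new entries. This
takes $O(\sum_n16^n)=O(L)$ steps.

\emph{Step 3. Local rules.} We add the following classical labels. Each row and
each column is either marked or unmarked. A site on a marked row and a marked
column is a \emph{crossing}. A further bit is constant along the diagonals
$x-y=\text{const}$. On marked lines it is required to be $1$ exactly at the
crossings. Let $\mathcal X$ and $\mathcal Y$ be the sets of marked columns and
rows. The rule implies $\mathcal X-x=\mathcal Y-y$ for every crossing $(x,y)$.
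So if there is a crossing, $\mathcal X$ and $\mathcal Y$ are cosets of one
subgroup of $\Z/L\Z$. Since $L$ is a power of $2$, the number $N$ of crossings
is either $1$ or even.

Suppose that $N=1$, and use the crossing as the origin. A one dimensional
cellular automaton simulates a multitape Turing machine in linear time, by
storing each tape as two systolic stacks; see \cite{Smi}. On a segment of $L$
cells with marked ends, it can therefore measure $L$, run the machine of Step
2, and shift the output into place, all in time $O(L)$. Enlarging the alphabet
and the neighborhood reduces the time to less than $L-1$. We require that the
marked row hold the initial configuration, and that each unmarked row be
obtained from the row below by one step. The last row then holds the four
sequences. Further rules copy $\alpha$ along columns, and copy $\gamma$ and
$\delta$ along the lines on which $x+y$ and $x+4y$ are constant. They copy
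$\beta$ along columns to the marked diagonal, and from there along rows. All
these rules have finite range.

For each position of the crossing there is exactly one admissible labeling. It
makes the letters \eqref{eqn:letters} available at $(x,y)$, where we use them
to select the tensor. If the crossing is at $z$, the contraction is
$T_z\psi_L$.

\emph{Step 4. Cancellation of the other labelings.} Add a label
$i\in\{0,1,2\}$ that is constant over the torus. Give every site the weight
$\omega^i$, where $\omega=e^{2\pi\sqrt{-1}/3}$. If $i=0$, give every crossing an
additional weight $-1$. Since $L^2\equiv1\pmod3$, the sum over $i$ multiplies
the contribution of each labeling by
$$(-1)^N+\omega+\omega^2=(-1)^N-1 .$$
This is $-2$ for $N=1$. It is $0$ for even $N$, including $N=0$.
\end{proof}

\begin{theorem}\label{thm:fermion}
For every $\nu\geq1$ there is an even tensor $A$, with finite dimensional
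physical and virtual spaces, with the following property. For all large
$L=16^\mu$ the uniform PEPS $\Psi_L(A)$ is nonzero, and after normalization it
is in the same phase as $\nu$ copies of the $p+ip$ state stacked with a product
state. The state and the connecting evolution are invariant under the group
$O(\nu)$ that rotates the copies.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:hierarchy} and \ref{prop:uniform} and by
\eqref{eqn:invariant}, $\Psi_L(A)$ is a nonzero multiple of $\Psi_L$. Now apply
Proposition~\ref{prop:phase}. Every fermionic operator in the definition of
$\Psi_L$ and in that proof is a function of Majorana bilinears summed over the
flavors. These commute with $O(\nu)$.
\end{proof}

For $\nu=2$, regard $SO(2)$ as charge conservation. The combinations
$(c_1\pm ic_2)/\sqrt2$ of the two flavors have opposite charges. After a
particle-hole transformation of one of them, $\Phi(\xi_0)^{\otimes2}$ is a
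filled band with Chern number $\pm1$. So the integer quantum Hall phase contains
an exact uniform PEPS, as a phase with $U(1)$ symmetry.

\section{Kitaev's chiral spin liquids}

We recall how Kitaev \cite{Kit2} couples fermions to a $\Z_2$ gauge field,
using the square lattice as in \cite{CSVJT}. Add four Majorana operators
$b_x^{\pm1},b_x^{\pm2}$ at each site, again with antiperiodic boundary
conditions. For the edge $e$ from $x$ to $x+e_k$, put
$u_e=ib_x^{+k}b_{x+e_k}^{-k}$. Let $|u\rangle$ be the state with all $u_e=1$.
Define the vacuum of the new modes by $ib_x^{-k}b_x^{+k}=1$. Along a row or a
column, antiperiodicity gives $\prod_eu_e=\prod_xib_x^{-k}b_x^{+k}$. This is the
only relation between the two families of operators. Hence $|u\rangle$ is even,
and it is a nonzero multiple of $\prod_e(1+u_e)\vac$.

Let $D_x$ be the total fermion parity at $x$. The \emph{spin} at $x$ is the
subspace $D_x=1$, which is purely even. For an even state $\psi$ put
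$$\mathcal G\psi=2^{(L^2-1)/2}\prod_x\frac{1+D_x}2\;(\psi\otimes|u\rangle).$$
A product of the $D_x$ over a nonempty proper subset of $\Lambda$ reverses some
$u_e$. So $\mathcal G$ is an isometry into the spin system. The state
$\mathcal G\Omega_L$ is the vortex free ground state of the $\Z_2$ gauge theory
of fermions with Chern number $\nu$. We call its phase \emph{Kitaev's phase of
index $\nu$}. According to \cite{Kit2}, it has chiral central charge $\nu/2$,
and its anyons depend on $\nu$ mod $16$. For $\nu=1$ they are the Ising anyons.
They form a Drinfeld center only if $16$ divides $\nu$.

\begin{theorem}\label{thm:spin}
For every $\nu\geq1$ there is an ordinary tensor $A'$, with finite dimensional
physical and virtual spaces, such that for all large $L=16^\mu$ the periodic
uniform PEPS $\Psi_L(A')$ is nonzero and lies in Kitaev's phase of index $\nu$.
\end{theorem}

\begin{proof}
Let $O$ be an even operator supported in a ball. Choose a rooted spanning tree
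of the ball. Multiply each mode at $y$ by the product of the $u_e$ along the
path from $y$ to the root. This defines a $*$-homomorphism $O\mapsto\hat O$. The
operator $\hat O$ is supported in the same ball and commutes with all $D_x$.
Moreover $\hat O\mathcal G=\mathcal GO$. Write the terms of the evolution in
Proposition~\ref{prop:phase} as telescoping sums over balls, and apply this map
to each summand. It follows that $\mathcal G\Psi_L$ and $\mathcal G\Omega_L$
are in the same phase as spin systems.

Each factor $1+u_e$ is a network with one wire of graded dimension $(1|1)$.
Stack these factors on the tensor $A$ of Theorem~\ref{thm:fermion} and project
each site onto $D_x=1$. This exhibits a nonzero multiple of $\mathcal G\Psi_L$
as a uniform graded PEPS whose physical legs are purely even.

It remains to remove the grading of the virtual legs. The open $L\times L$
array is a planar composition of even maps, so it involves no Koszul signs. It
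maps the left and bottom legs to the top and right legs. Let $p_1$ be the total
parity of the horizontal bonds along a vertical cut, and let $p_2$ be the total
parity of the vertical bonds along a horizontal cut. To close the torus, we
exchange the two groups of output legs and take the supertrace. These
operations give the signs $(-1)^{p_1p_2}$ and $(-1)^{p_1+p_2}$. The second sign
is canceled by the antiperiodic boundary condition. So the graded contraction
is the ordinary contraction with the additional weight $(-1)^{p_1p_2}$.

All tensors and physical legs are even, so $p_1$ and $p_2$ do not depend on the
positions of the cuts. We evaluate them next to the marked column and the
marked row of Proposition~\ref{prop:uniform}. On each marked line, add a bit
that leaves each crossing with the value $0$ and sums the parities of the bonds
that it passes. At a crossing, insert the weight $-1$ if both incoming bits are
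$1$. For $N=1$ this gives $(-1)^{p_1p_2}$. The labelings with even $N$ still
cancel. The resulting tensor $A'$ is ungraded, and $\Psi_L(A')$ is a nonzero
multiple of $\mathcal G\Psi_L$.
\end{proof}

Theorem~\ref{thm:spin} shows that exact uniform tensor networks reach phases
beyond those of the Kitaev models based on quantum groupoids. Any no-go theorem
for chiral PEPS must therefore assume more than translation invariance, finite
bond dimension and membership in a gapped phase.

Our construction leaves room for such further assumptions. The bond dimension
is enormous, and we make no claim that the tensors are injective. The
restriction to $L=16^\mu$ is used in the layout and in the cancellation of
Proposition~\ref{prop:uniform}. The gapped parent Hamiltonians have stretched
exponential tails, and we do not claim that the finite range parent Hamiltonian
of the PEPS is gapped. We do not know whether a chiral PEPS can have
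exponentially decaying correlations, or be the ground state of a gapped
frustration-free Hamiltonian of finite range.

\end{document}
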